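\documentclass{amsart}
\usepackage{amssymb,esint}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}
\title[Stability of Serrin's problem without geometric assumptions]{Sharp Stability of Serrin's Problem without Geometric Assumptions and Convergence of Contact Angle Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded $C^2$ open set $\Omega\subset\R^N$ with torsion function $u$ is close in measure to a finite union of equal balls, with a relative error which is linear in
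\[\big\||Du|^2-1\big\|_{L^1(\partial\Omega)}.\]
The constant depends only on the dimension. No interior ball, John, connectedness, diameter or gradient bound is assumed. The rate and the dependence on the volume are optimal, and in the plane the estimate is false with $|Du|-1$ in place of $|Du|^2-1$. We also show that, below the energy of two drops, the energy dissipation of the quasi-static droplet model controls the energy gap. Global classical solutions in this energy range therefore converge exponentially to a ball, with no uniform regularity hypothesis.
\end{abstract}
\maketitle

\section{Introduction}
Fix $N\geq2$ and $\Vol>0$. We call $\Omega\subset\R^N$ \emph{admissible} if it is a nonempty bounded open set with $C^2$ boundary, connected or not. Such a set determines a function $u=u_\Omega$ and a number $\lambda(\Omega)>0$ through
\[-\Delta u=\lambda(\Omega)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad\int_\Omega u\,dx=\Vol.\]
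In the quasi-static model of a spreading drop \cite{Gr}, $u$ is the height of the liquid, and the wetted region $\Omega_t$ moves with normal velocity
\begin{equation}\label{P}\tag{P}
\mathcal V_n=|Du_{\Omega_t}|^2-1\quad\text{on }\partial\Omega_t.
\end{equation}
This is a gradient flow of $\J(\Omega)=\int_\Omega|Du|^2dx+|\Omega|$, whose first variation is the measure $(1-|Du|^2)\,d\sigma$ on $\partial\Omega$. We will measure the first variation in two ways,
\[\delta(\Omega)=\int_{\partial\Omega}\big||Du|^2-1\big|\,d\sigma\quad\text{and}\quad\D(\Omega)=\int_{\partial\Omega}(|Du|^2-1)^2\,d\sigma.\]
The first is its total variation. The second is the dissipation rate of \eqref{P}:
\begin{equation}\label{diss}
\frac{d}{dt}\J(\Omega_t)=-\D(\Omega_t).
\end{equation}

The equilibria solve the overdetermined problem $|Du|=1$ on $\partial\Omega$. By the theorem of Serrin \cite{Se} and Weinberger \cite{We}, they are unions of $k\geq1$ disjoint balls, with radius $r_k$ and total energy $\J_k$ given by
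\[r_k=k^{-\frac1{N+1}}r_*,\qquad\J_k=k^{\frac1{N+1}}\J(B_{r_*}),\qquad r_*^{N+1}=\omega_N^{-1}(N+2)\Vol.\]
We ask how far an arbitrary admissible set can be from an equilibrium, given $\delta$ or $\D$. The aim is to answer with constants that involve only quantities which the flow controls.

\subsection{Stability results for the Serrin problem}
The method of moving planes gives stability of the ball in terms of $C^1$ or Lipschitz norms of $|Du|-1$. The rate is logarithmic in Aftalion, Busca and Reichel \cite{ABR} and H\"older in Ciraolo, Magnanini and Vespri \cite{CMV}. Gilsbach and Onodera \cite{GO} obtained linear estimates near the ball in H\"older norms. Integral norms were first used by Brandolini, Nitsch, Salani and Trombetti \cite{BNST}. They showed that $\Omega$ is close to a union of balls, with a small H\"older exponent, if $|Du|-1$ is small in $L^1(\partial\Omega)$ and its positive part is small in $L^\infty(\partial\Omega)$.

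The result closest to ours is due to Feldman \cite{F}, who proved that for some ball of radius $r_*$
\begin{equation}\label{feld}
\frac{|\Omega\Delta B_{r_*}|}{|B_{r_*}|}\leq C\big(r_*^{1-N}\D(\Omega)\big)^{1/2}.
\end{equation}
Here $\Omega$ is connected, and $C$ depends on its diameter, its John constant and the radius in an interior ball condition. Magnanini and Poggesi \cite{MP1,MP2} estimated the width of an annulus containing $\partial\Omega$, with constants depending on the diameter and on interior and exterior ball radii. Their exponent is at most $1$ for the $L^2$ deviation and at most $1/2$ for the $L^1$ deviation. For rough sets, rigidity was proved by Figalli and Zhang \cite{FZ1} under a density bound, and Zhang \cite{Z} showed that it can fail for rectifiable planar domains. For the parallel problem of almost constant mean curvature, estimates allowing several balls, with H\"older rates, are proved in \cite{CM,Po}.

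Our main result removes all of the geometric hypotheses and replaces the $L^2$ norm by the $L^1$ norm, while keeping the linear rate.

\begin{theorem}\label{main}
Let $\Omega$ be admissible and $r=N/\lambda(\Omega)$. There are an integer $k\geq0$ and points $z_1,\dots,z_k\in\R^N$ such that
\begin{equation}\label{mainest}
\frac1{r^N+|\Omega|}\Big\|\one_\Omega-\sum_{i=1}^k\one_{B_r(z_i)}\Big\|_{L^1(\R^N)}\leq\frac{C(N)}{r^{N-1}}\int_{\partial\Omega}\big||Du|^2-1\big|\,d\sigma.
\end{equation}
\end{theorem}

The norm on the left bounds both $|\Omega\Delta\bigcup_iB_r(z_i)|$ and the total overlap of the balls. In terms of the equilibria of \eqref{P} the result reads as follows.

\begin{corollary}\label{cor}
Let $\Omega$ be admissible with $\J(\Omega)\leq\Lambda\J_1$. There are $k\geq1$ and $z_1,\dots,z_k$ such that
\begin{multline*}
r_*^{-N}\Big\|\one_\Omega-\sum_{i=1}^k\one_{B_{r_k}(z_i)}\Big\|_{L^1}+r_*^{-N}|\J(\Omega)-\J_k|\\
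\leq C(N,\Lambda)\min\Big\{r_*^{1-N}\delta(\Omega),\ \big(r_*^{1-N}\D(\Omega)\big)^{1/2}\Big\}.
\end{multline*}
If $\Lambda<2^{1/(N+1)}$, one can take $k=1$.
\end{corollary}

This contains \eqref{feld}, without the interior ball condition; see Remark~\ref{john}. To our knowledge a linear bound by the $L^1$ deviation is new even for uniformly smooth domains.

The examples in Appendix~\ref{examples} show that Theorem~\ref{main} is optimal in several senses. The exponent of $\delta$ cannot be raised, and the power of $|\Omega|$ cannot be lowered. For $N\geq3$ the balls cannot be required to be exactly disjoint. For $N=2$, smallness of $\int_{\partial\Omega}||Du|-1|\,d\sigma$ does not give even qualitative stability. We do not treat the intermediate deviations $\int_{\partial\Omega}||Du|^p-1|\,d\sigma$ with $1<p<2$.

\subsection{Stability of equilibria for the droplet model}
Local existence of smooth solutions of \eqref{P}, and stability of the ball under small smooth perturbations, are proved in \cite{EG,Gu}. Feldman and Kim \cite{FK} proved convergence, without a rate, under a reflection condition. In \cite{F} the dynamics are studied under the hypothesis that the constants in \eqref{feld} stay bounded for all time. That paper also proposes, as the ideal estimate, a bound of the energy gap by $\D$ with a constant controlled along the flow. We prove this bound in the largest possible energy range.

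\begin{theorem}\label{gap}
If $\Omega$ is admissible and $\J(\Omega)\leq\Lambda\J_1$ with $\Lambda<2^{1/(N+1)}$, then
\[\J(\Omega)-\J(B_{r_*})\leq C(N,\Lambda)\,r_*\int_{\partial\Omega}(|Du|^2-1)^2\,d\sigma.\]
\end{theorem}

Two balls of radius $r_2$ show that the threshold is sharp. For the perimeter, an inequality of this type is known in $\R^3$ below the two-ball threshold \cite{JMOS}, and in all dimensions for sets of small excess \cite{FZ2}.

By a \emph{classical solution} of \eqref{P} we mean a family of admissible sets $\Omega_t=\Phi_t(\Omega_0)$ with normal velocity \eqref{P}, where $\Phi_t$ is a $C^1$ curve of $C^2$ diffeomorphisms. No bounds on $\Phi_t$ uniform in time are required.

\begin{theorem}\label{dyn}
Let $(\Omega_t)_{t\geq0}$ be a classical solution of \eqref{P}. Then $\J(\Omega_t)\to\J_k$ for some integer $k\geq1$. If $\J(\Omega_0)\leq\Lambda\J_1$ with $\Lambda<2^{1/(N+1)}$, then there is a point $z$ such that for all $t\geq0$
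\[r_*^{-N}|\Omega_t\Delta B_{r_*}(z)|^2\leq C\big(\J(\Omega_t)-\J_1\big)\leq C\big(\J(\Omega_0)-\J_1\big)e^{-ct/r_*},\]
where $C,c>0$ depend only on $N$ and $\Lambda$.
\end{theorem}

We do not address the global existence of classical solutions.

\subsection{Notation}
Positive constants $C,c$, and those implicit in $O(\cdot)$, depend only on $N$ unless we say otherwise. We write $\omega_N=|B_1|$, $\nu$ for the outer unit normal and $\sigma$ for surface measure on $\partial\Omega$. The function $u$ is extended by zero, and $g=|Du|$ on $\partial\Omega$. For admissible sets $u\in C^1(\overline\Omega)$, and $g>0$ by the Hopf lemma.

\section{Stability result for general domains}\label{stab}
Replacing $\Omega$ by $\Omega/r$ and $u$ by $u(rx)/r$, we assume until Section~\ref{volume} that
\[-\Delta u=N\ \text{ in }\Omega\quad\text{and}\quad\delta=\delta(\Omega)\leq1.\]
Indeed, if $\delta>1$ then Theorem~\ref{main} holds with $k=0$. The model solutions are now $q_z(x)=\frac12(1-|x-z|^2)$ on $B_1(z)$.

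We first describe the strategy. Weinberger's function \cite{We}
\[P=|Du|^2+2u\]
equals $1$ for the model solutions. The proofs in \cite{F,MP1,MP2} estimate $\int u\,\Delta P$, which is quadratic in the distance to a ball, and then use Poincar\'e and trace inequalities in $\Omega$. The geometric hypotheses enter through these inequalities. We work instead with
\[\E=\int_\Omega|P-1|\,dx,\]
which is linear in the distance. Subharmonicity bounds $(P-1)_+$, and a localized Pohozaev identity bounds the mean of $P-1$. Together they give $\E\leq C(1+|\Omega|)\delta$. We then show that $\E$ controls the distance to a union of balls. Near its high points $u$ is close to some $q_z$, which locates the centers. An almost divergence free vector field carries this information out to the boundary.

\subsection{Integration by parts identities}
Let $A=D^2u+\Id$. Then $DP=2A\,Du$ and $\Delta P=2|A|^2$ in $\Omega$. Hence
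\begin{equation}\label{sub}
\Delta\sqrt P=P^{-1/2}\big(|A|^2-P^{-1}|A\,Du|^2\big)\geq0.
\end{equation}
If $V\in C(\overline\Omega)$ is subharmonic in $\Omega$, or is $C^2$ in $\Omega$ with $u\Delta V\in L^1$, then
\begin{equation}\label{green}
\int_\Omega u\,\Delta V+N\int_\Omega V\,dx=\int_{\partial\Omega}gV\,d\sigma.
\end{equation}
Here $\Delta V$ may be a measure. To see this, apply Green's formula on $\{u>t\}$, which is smooth for small $t$, and let $t\downarrow0$. We will also use
\[\int_{\partial\Omega}g\,d\sigma=N|\Omega|,\qquad\int_\Omega|Du|^2=N\int_\Omega u,\qquad\int_\Omega P=(N+2)\int_\Omega u.\]
The first of these gives $\sigma(\partial\Omega)\leq N|\Omega|+\delta$. By Cauchy--Schwarz, for any value of $\delta$,
\begin{equation}\label{cs}
\delta^2\leq(N|\Omega|+\delta)\,\D.
\end{equation}

We need the Pohozaev identity in the following form.

\begin{lemma}\label{poh}
For every Lipschitz vector field $\xi$ on $\R^N$,
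\[\Big|N\int_\Omega(P-1)\,dx-\int_{\partial\Omega}(g^2-1)\,\xi\cdot\nu\,d\sigma\Big|\leq C\int_\Omega(1+P)\,|D\xi-\Id|\,dx.\]
\end{lemma}
\begin{proof}
The tensor $T=2Du\otimes Du-(|Du|^2-2Nu+1)\Id$ is divergence free in $\Omega$, and $T\nu=(g^2-1)\nu$ on $\partial\Omega$. So the boundary integral equals $\int_\Omega T:D\xi$. It remains to note that $|T|\leq C(1+P)$ and
\[\int_\Omega\operatorname{Tr}T=N(N+2)\int_\Omega u-N|\Omega|=N\int_\Omega(P-1).\qedhere\]
\end{proof}

\subsection{An $L^1$ estimate on the $P$-function}
\begin{proposition}\label{Pest}
We have $\E\leq C(1+|\Omega|)\,\delta$.
\end{proposition}

We begin with one-sided bounds. Define
\[f=(P-4)_+\one_\Omega,\qquad\kappa=f\,dx+\one_{\{g<1/2\}}\,\sigma.\]
Then $|Du|\leq2+f$ and $|Du|^2\leq4+f$ almost everywhere in $\R^N$.

\begin{lemma}\label{upper}
We have $u\leq C$, $\ \int_\Omega(P-1)_+\leq C\delta$, and $\kappa(\R^N)\leq C\min\{\delta,\D\}$.
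\end{lemma}
\begin{proof}
For $s\in\{1,2\}$ let $V_s=(\sqrt P-s)_+$, which is subharmonic by \eqref{sub}. By \eqref{green},
\begin{equation}\label{bs}
\int_\Omega u\,\Delta V_s+N\int_\Omega V_s=b_s:=\int_{\partial\Omega}g(g-s)_+\,d\sigma.
\end{equation}
Both terms on the left are nonnegative. Also $b_1\leq\delta$ and $b_2\leq\min\{\delta,\D\}$.

Let $M=\max u=u(y)$. The function $u+\frac12|x-y|^2$ is subharmonic in $\R^N$, and $2u\leq\sqrt{2M}(1+V_1)$ in $\Omega$. Therefore
\[M\leq\tfrac12+\fint_{B_1(y)}u\leq\tfrac12+C\sqrt M,\]
so $M\leq C$.

Next test $\Delta V_s$ with the compactly supported $C^{1,1}$ function $(u-t)_+^2$ and let $t\downarrow0$. Using \eqref{bs} we get
\[2\int_\Omega V_s|Du|^2=\int_\Omega u^2\Delta V_s+2N\int_\Omega uV_s\leq2Mb_s.\]
Hence $\int_\Omega V_sP\leq Cb_s$. Since $(P-s^2)_+\leq2V_sP$, this bounds $\int(P-1)_+$ and $\int f$. Finally $\sigma(\{g<1/2\})\leq2\min\{\delta,\D\}$.
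\end{proof}

Without a diameter bound we cannot take $\xi=x$ in Lemma~\ref{poh}. The next lemma, a variant of De Giorgi's density argument, lets us discard the thin parts of $\Omega$.

\begin{lemma}\label{dens}
There is $\eta=\eta(N)\in(0,1)$ such that, for every $x\in\R^N$,
\[|\Omega\cap B_2(x)|\leq\eta\quad\Longrightarrow\quad|\Omega\cap B_1(x)|\leq C\kappa(B_2(x)).\]
\end{lemma}
\begin{proof}
Take $x=0$, put $m(s)=|\Omega\cap B_s|$, and suppose $m(1)>0$. For a.e.\ $s\in(1,2)$, the divergence theorem in $\Omega\cap B_s$ gives
\[\int_{\partial\Omega\cap B_s}g\,d\sigma\leq Nm(s)+2m'(s)+\int_{\partial B_s}f.\]
Also $\sigma(B_s)\leq2\int_{\partial\Omega\cap B_s}g\,d\sigma+\kappa(B_2)$. By the isoperimetric inequality,
\[c\,m^{1-1/N}\leq\sigma(B_s)+m'\leq2Nm+5m'+\kappa(B_2)+2\int_{\partial B_s}f.\]
For small $\eta$ the term $2Nm$ is absorbed on the left. Divide by $m(s)^{1-1/N}$ and integrate over $(1,2)$ to get
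\[c/2\leq5N\eta^{1/N}+3\kappa(B_2)\,m(1)^{1/N-1}.\]
For small $\eta$ this yields $m(1)\leq m(1)^{1-1/N}\leq C\kappa(B_2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pest}]
Cover $\R^N$ by the balls $B_1(x)$ with $x\in N^{-1/2}\mathbb Z^N$. The doubled balls have bounded overlap. Let $G$ be the union of those $B_1(x)$ for which $|\Omega\cap B_2(x)|>\eta$; there are at most $C|\Omega|$ of them. Since $1+P\leq5+f$, Lemmas~\ref{upper} and~\ref{dens} give
\[\int_{\Omega\setminus G}(1+P)\leq C\kappa(\R^N)\leq C\delta.\]
Let $G_i\subset\R$ be the projection of $G$ on the $i$-th axis, and define
\[\xi_i(x)=|G_i\cap(-\infty,x_i)|.\]
Then $|\xi|\leq C|\Omega|$, $|D\xi|\leq C$, and $D\xi=\Id$ in $G$. Lemma~\ref{poh} gives $|\int_\Omega(P-1)|\leq C(1+|\Omega|)\delta$. We conclude from $\E=2\int_\Omega(P-1)_+-\int_\Omega(P-1)$ and Lemma~\ref{upper}.
\end{proof}

\subsection{Locating the centers}
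Fix $a=10^{-3}$ and define
\[K=\{2u\geq1-a^2\},\qquad e(y)=\int_{\Omega\cap B_1(y)}|P-1|\,dx.\]
The boundary may pass arbitrarily close to a point of $K$, since $\Omega$ may have small holes. Their effect is the term $p$ in the next lemma.

\begin{lemma}\label{core}
There is $\e_0=\e_0(N)>0$ with the following property. If $y\in K$ and $e(y)\leq\e_0$, there is a point $z$ with $|z-y|\leq2a$ such that in $B_{1/20}(z)$
\[u=q_z+h-p,\qquad|h|+|Dh|\leq Ce(y),\qquad p\geq0,\]
and
\[\int_{B_{1/20}(z)}\big(p+|Dp|^2\big)\leq C\int_{B_1(y)}f\leq Ce(y).\]
\end{lemma}
\begin{proof}
Take $y=0$, and write $e=e(0)$ and $e'=\int_{B_1}f\leq e$.

\emph{Step 1: the holes are small.} Since $u+\frac12|x|^2$ is subharmonic, $\fint_{B_a}u\geq\frac12-a^2$. Integrate $|Du|\leq2+f$ along the segment from $x'\in B_a$ to $x\in B_{0.12}$, and average in $x'$. This gives, for a.e.\ $x\in B_{0.12}$,
\[u(x)\geq\tfrac14-R(x),\qquad R(x)=\fint_{B_a}\int_0^1f(x'+t(x-x'))\,dt\,dx'.\]
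We have $\int_{B_{0.12}}R\leq Ce'$, by integrating first in $x$ when $t\geq\frac12$ and first in $x'$ when $t<\frac12$. Hence the set $S=\{u<\frac18\}\cap B_{0.12}$ satisfies
\begin{equation}\label{holes}
|S|\leq Ce',\qquad\int_S|Du|^2\leq4|S|+e'\leq Ce'.
\end{equation}
The nonnegative measure $\mu=\Delta u+N=N\one_{\R^N\setminus\Omega}\,dx+g\,\sigma$ is concentrated on $\{u=0\}$. Test it with $\phi=\zeta(1-8u)_+$, where $\zeta\geq0$ is a cutoff supported in $B_{0.12}$ and equal to $1$ on $B_{0.11}$. By \eqref{holes},
\[\mu(B_{0.11})\leq\int(N\phi-Du\cdot D\phi)\leq C\int_S(1+|Du|^2)\leq Ce'.\]

\emph{Step 2: filling the holes.} Let $U$ solve $-\Delta U=N$ in $B_{0.11}$ with $U=u$ on the boundary. Then $p=U-u$ is the Green potential of $\mu$ in this ball, and $0\leq p\leq U\leq C$. The Green function of the ball and its gradient are bounded by $C|x-x'|^{1-N}$. Thus
\[\int_{B_{0.11}}(p+|Dp|)\leq Ce',\qquad\int_{B_{0.11}}|Dp|^2=\int p\,d\mu\leq Ce'.\]
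In $B_{0.1}$ we have $|DU|\leq C$ by interior estimates, and $B_{0.1}\setminus\Omega\subset S$. Therefore $P_U=|DU|^2+2U$ satisfies
\begin{equation}\label{PU}
\|P_U-1\|_{L^1(B_{0.1})}\leq Ce.
\end{equation}
Test $\Delta P_U=2|D^2U+\Id|^2$ with a cutoff. By \eqref{PU}, $\int_{B_{0.09}}|D^2U+\Id|^2\leq Ce$. The entries of $D^2U+\Id$ are harmonic, so they are bounded by $C\sqrt e$ in $B_{0.08}$.

Set $z=DU(0)$ and $h=U-q_z$. Then $h$ is harmonic, $Dh(0)=0$, and $|Dh|^2\leq Ce$ in $B_{0.08}$. Since $P_U$ is subharmonic and $U\geq u$,
\[|z|^2=P_U(0)-2U(0)\leq1+Ce-(1-a^2)\leq4a^2\]
if $\e_0$ is small.

\emph{Step 3: from $\sqrt e$ to $e$.} A direct computation gives
\[P_U-1=2H+|Dh|^2,\qquad H=h-(x-z)\cdot Dh.\]
So $\|H\|_{L^1(B_{0.08})}\leq Ce$. As $H$ is harmonic, $\|H\|_{C^2(B_{0.06})}\leq Ce$. Now $D^2H=-D^2h-((x-z)\cdot D)D^2h$, which integrates to
\[D^2h(x)=-\int_0^1D^2H(z+t(x-z))\,dt.\]
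Thus $|D^2h|\leq Ce$ in $B_{1/20}(z)$. This ball contains $0$, where $Dh$ vanishes, and $h(z)=H(z)$. The bounds on $h$ and $Dh$ follow.
\end{proof}

Call $y\in K$ \emph{good} if $e(y)\leq\e_0$. Choose a maximal family $y_1,\dots,y_k$ of good points with mutual distances at least $10a$; it may be empty. Let $z_1,\dots,z_k$ be the points given by Lemma~\ref{core}. The balls $B_a(z_i)$ are disjoint, and every good point lies in some $B_{1/20}(z_i)$. The balls $B_1(y_i)$ have bounded overlap, and $\int_{\R^N}e(y)\,dy=\omega_N\E$. Using Chebyshev's inequality for the points that are not good, we obtain
\begin{equation}\label{select}
\sum_ie(y_i)\leq C\E,\qquad\Big|K\setminus\bigcup_iB_{1/20}(z_i)\Big|\leq C\E.
\end{equation}

\subsection{The distance estimate in measure}
Theorem~\ref{main} follows from Proposition~\ref{Pest} and the next result.

\begin{proposition}\label{rigid}
With the centers chosen above, $\big\|\one_\Omega-\sum_i\one_{B_1(z_i)}\big\|_{L^1}\leq C\E$.
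\end{proposition}
\begin{proof}
Let $F=\bigcup_iB_1(z_i)$. From $|w|=2w_+-w$ we get
\[\Big\|\one_\Omega-\sum_i\one_{B_1(z_i)}\Big\|_{L^1}=2|\Omega\setminus F|+k\omega_N-|\Omega|.\]
So it suffices to bound $k\omega_N-|\Omega|$ and $|\Omega\setminus F|$ from above by $C\E$.

Define $\rho=\sqrt{(1-2u)_+}$, which for the model solution $q_z$ is $|x-z|$. Then $K=\{\rho\leq a\}$, $\rho<1$ in $\Omega$, and $\rho=1$ outside $\Omega$. In $\Omega\cap\{\rho>0\}$ we have $D\rho=-Du/\rho$, and so
\begin{equation}\label{eik}
|D\rho|^2-1=\frac{P-1}{\rho^2},\qquad\dv(\rho^{1-N}D\rho)=-N\,\frac{P-1}{\rho^{N+2}}.
\end{equation}
Consequently, for every Lipschitz function $\phi$ vanishing on $\partial\Omega$ and on $\{\rho\leq a/2\}$,
\begin{equation}\label{flux}
\Big|\int_\Omega\rho^{1-N}D\rho\cdot D\phi\,dx\Big|\leq C\|\phi\|_\infty\,\E.
\end{equation}
We apply this to two test functions.

\emph{The number of balls.} Fix a smooth $\Theta\geq0$ on $[0,1]$ with $\Theta=1$ on $[0,a/2]$, $\Theta=0$ on $[a,1]$, and $N\int_0^1\Theta(s)s^{N-1}ds=1$. The function
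\[\phi=\int_0^\rho(\Theta(s)-1)s^{N-1}ds\]
is allowed in \eqref{flux}, and $\rho^{1-N}D\rho\cdot D\phi=(\Theta(\rho)-1)|D\rho|^2$. Together with \eqref{eik} this gives
\[|\Omega|\geq\int_{\R^N}\Theta(\rho)\,dx-C\E.\]
Now $\Theta(\rho)$ is a Lipschitz function of $u$. By Lemma~\ref{core},
\[\int_{B_a(z_i)}\Theta(\rho)\geq\int_{B_a}\Theta(|x|)\,dx-C\int_{B_a(z_i)}|u-q_{z_i}|\geq\omega_N-Ce(y_i).\]
Summing over $i$ and using \eqref{select}, we find $k\omega_N-|\Omega|\leq C\E$.

\emph{The part of $\Omega$ outside the balls.} Let $d(x)=\min\{1,|x-z_1|,\dots,|x-z_k|\}$, so that $F=\{d<1\}$. Fix a smooth nondecreasing $\zeta$ with $\zeta=0$ on $[0,a/2]$ and $\zeta=1$ on $[a,1]$. The function $\phi=\zeta(\rho)(d-\rho)_+$ is allowed in \eqref{flux}. Almost everywhere in $\Omega\cap\{\rho>a/2\}$,
\[D\rho\cdot D\phi=\zeta'(\rho)|D\rho|^2(d-\rho)_++\zeta(\rho)\one_{\{d>\rho\}}\big(D\rho\cdot Dd-|D\rho|^2\big).\]
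In $\Omega\cap F$ the last bracket is at most $|D\rho|-|D\rho|^2\leq\big||D\rho|^2-1\big|$. In $\Omega\setminus F$ we have $d>\rho$ and $Dd=0$ a.e., so the bracket is at most $-1+\big||D\rho|^2-1\big|$. Since $1\leq\rho^{1-N}\leq C$ on the region considered, \eqref{eik} and \eqref{flux} yield
\[|\Omega\setminus(F\cup K)|\leq C\E+C\int_{\{a/2\leq\rho\leq a\}}(d-\rho)_+\,dx.\]
In $B_{1/20}(z_i)\cap\{\rho\geq a/2\}$, Lemma~\ref{core} and $p\geq0$ give
\[d-\rho\leq|x-z_i|-\rho=\frac{2(u-q_{z_i})}{|x-z_i|+\rho}\leq Ce(y_i).\]
By \eqref{select}, the last integral and $|K\setminus F|$ are both at most $C\E$. Hence $|\Omega\setminus F|\leq C\E$.
\end{proof}

\subsection{The volume constraint}\label{volume}
We return to the original variables. Let $r=N/\lambda(\Omega)$, and mark the rescaled objects with a tilde. Thus $\tilde\Omega=\Omega/r$, $\tilde\delta=r^{1-N}\delta$ and $\tilde\D=r^{1-N}\D$. Put
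\[v=\frac{|\tilde\Omega|}{\omega_N},\qquad\tau=\frac{N+2}{\omega_N}\int_{\tilde\Omega}\tilde u=\frac1{\omega_N}\int_{\tilde\Omega}\tilde P=\Big(\frac{r_*}r\Big)^{N+1}.\]
Then $\J(\Omega)=\omega_Nr^N\big(\frac N{N+2}\tau+v\big)$ and $\J_1=\frac{2N+2}{N+2}\omega_Nr_*^N$, so
\begin{equation}\label{ratio}
\frac{\J(\Omega)}{\J_1}=\frac{N\tau+(N+2)v}{(2N+2)\,\tau^{N/(N+1)}}.
\end{equation}
Saint-Venant's inequality says that balls maximize $\int\tilde u$ among sets of given measure, that is, $v\geq\tau^{N/(N+2)}$. With \eqref{ratio} and the AM--GM inequality it gives $\J(\Omega)\geq\J_1$.

\begin{proof}[Proof of Corollary~\ref{cor}]
Constants here depend on $N$ and $\Lambda$. By \eqref{ratio}, $\tau\leq C$ and $v\leq C\tau^{N/(N+1)}$. Saint-Venant's inequality then gives $\tau\geq c$. So $r$ is comparable to $r_*$ and $v\leq C$, and \eqref{cs} implies
\begin{equation}\label{deltaD}
\min\{\tilde\delta,1\}\leq C\tilde\D^{1/2}.
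\end{equation}
If $\tilde\delta$ exceeds a small constant $\delta_1(N,\Lambda)$, the claim is trivial with $k=1$. Otherwise, Propositions~\ref{Pest} and~\ref{rigid} give
\begin{equation}\label{vt}
|v-k|+|\tau-k|\leq C\tilde\delta.
\end{equation}
Hence $1\leq k\leq C$, $r/r_k=1+O(\tilde\delta)$, and $\J(\Omega)/\J_1=k^{1/(N+1)}+O(\tilde\delta)$. The estimate now follows from Theorem~\ref{main} and \eqref{deltaD}. If $\Lambda<2^{1/(N+1)}$ and $\delta_1$ is small, the last identity forces $k=1$.
\end{proof}

\begin{remark}\label{john}
Let $r_*=1$, and suppose $L^{-1}\leq\operatorname{diam}\Omega\leq L$. Suppose also that $\Omega$ is an $L$-John domain: each $x\in\Omega$ is joined to a base point by a curve $\gamma$ with $\operatorname{dist}(\gamma(t),\partial\Omega)\geq|\gamma(t)-x|/L$. Then $\Omega$ contains a ball of radius $c(N,L)$, so $\J(\Omega)\leq C(N,L)$.

Moreover $k=1$ when $\delta$ is small in terms of $N$ and $L$. If not, a sequence of such domains converges in measure to a union $F$ of $k\geq2$ disjoint open balls. Along a subsequence the base points converge to a point outside one of these balls, say $B$. John curves starting near the center of $B$ then produce a ball contained in $\overline F$ and centered on $\partial B$, which is impossible. Thus \eqref{feld} holds with $C=C(N,L)$, and also with $\delta$ in place of $\D^{1/2}$.
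\end{remark}

\section{Exponential convergence to equilibrium}
Corollary~\ref{cor} bounds the energy gap by $\D^{1/2}$, whereas Theorem~\ref{gap} requires $\D$. To gain this power we use the weighted Hessian identity and the trace identity of \cite{F}; see also \cite{MP1}. The new ingredient is a substitute for the weighted Poincar\'e inequality. It holds with a dimensional constant, at the cost of an error of order $\D$.

\subsection{Quadratic estimates near one ball}
In this subsection we use the normalization and notation of Section~\ref{stab}. Fix a smooth compactly supported vector field $\xi$ with $\xi(x)=x$ in $B_4$, and set $W=Du+\xi$.

\begin{proposition}\label{quad}
There is $\delta_0(N)>0$ such that, if $\frac12\omega_N\leq|\Omega|\leq\frac32\omega_N$ and $\delta\leq\delta_0$, then after a translation
\begin{equation}\label{quadest}
\int_\Omega u|A|^2\,dx+\int_\Omega|W|^2\,dx+\int_{\partial\Omega}|W|^2\,d\sigma\leq C\D.
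\end{equation}
Moreover,
\begin{equation}\label{energy}
|\Omega|-N\int_\Omega u\,dx\leq\frac{2\omega_N}{N+2}+C\D.
\end{equation}
\end{proposition}
\begin{proof}
By Proposition~\ref{Pest} and \eqref{cs}, $\E\leq C\delta\leq C\D^{1/2}$. For small $\delta_0$, Proposition~\ref{rigid} forces $k=1$, and we take $z_1=0$. All points of $K$ are good, so $K\subset B_{1/20}$. There $W=Dh-Dp$, and Lemmas~\ref{upper} and~\ref{core} give
\begin{equation}\label{inner}
\int_K|W|^2\leq C\E^2+C\int f\leq C\D.
\end{equation}
Since $|\Omega\setminus B_1|\leq C\delta_0$, Lemma~\ref{dens} applies at every $x$ with $|x|\geq3$. Covering $\R^N\setminus B_4$ as before, we get
\begin{equation}\label{outer}
\int_{\Omega\setminus B_4}(1+P)\leq C\kappa(\R^N)\leq C\D.
\end{equation}
We use \eqref{outer} for all errors caused by the truncation of $x$. Let $X=\int_\Omega u|A|^2$, which is finite by \eqref{green}. Since $DW=A+D\xi-\Id$ and $\Delta W=\Delta\xi$,
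\begin{equation}\label{DW}
\int_\Omega u\big(|DW|^2+|W||\Delta W|\big)\leq C(X+\D).
\end{equation}

\emph{The Hessian.} Take $V=P-1$ in \eqref{green}, and use Lemma~\ref{poh} and \eqref{outer}. As $W\cdot\nu=\xi\cdot\nu-g$, we obtain
\begin{equation}\label{hess}
2X=-\int_{\partial\Omega}(g^2-1)\,W\cdot\nu\,d\sigma+O(\D)\leq\D^{1/2}\|W\|_{L^2(\partial\Omega)}+C\D.
\end{equation}

\emph{The trace.} Take $V=|W|^2$ in \eqref{green} and use \eqref{DW}. This bounds $\int_{\partial\Omega}g|W|^2$. On $\{g<1/2\}$ we have $|W|\leq C$, and this set has area at most $2\D$. Therefore
\begin{equation}\label{trace}
\int_{\partial\Omega}|W|^2\,d\sigma\leq C\int_\Omega|W|^2\,dx+C(X+\D).
\end{equation}

\emph{The Poincar\'e inequality.} Let $V=(1-P)_+^2$. The function $V+2P$ is a convex nondecreasing function of $P\geq0$, hence is subharmonic. So \eqref{green} applies to $V$ by linearity, and $\Delta V\geq-4|A|^2$. This gives $N\int_\Omega V\leq\D+4X$. In particular, the set $Y=\{x\in\Omega:P<1-a^2/2\}$ satisfies
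\begin{equation}\label{Y}
|Y|\leq C(X+\D),\qquad|W|\leq C\ \text{ on }Y.
\end{equation}
In $\Omega\setminus(K\cup Y)$ we have $|Du|^2\geq a^2/2$. Set $\beta=1+2(N+1)/a^2$ and $\psi=e^{\beta u}-1$. Since $u\leq C$,
\[\dv(\psi\,Du)\geq e^{\beta u}\big(\beta|Du|^2-N\big)\geq1+|Du|^2-C\one_{K\cup Y}.\]
Multiply by $|W|^2$ and integrate by parts. There is no boundary term, because $\psi=0$ on $\partial\Omega$. We get
\begin{align*}
\int_\Omega(1+|Du|^2)|W|^2&\leq C\int_{K\cup Y}|W|^2+2\int_\Omega\psi\,|Du||W||DW|\\
&\leq C\int_{K\cup Y}|W|^2+\int_\Omega|Du|^2|W|^2+\int_\Omega\psi^2|DW|^2.
\end{align*}
Since $\psi^2\leq Cu$, the estimates \eqref{inner}, \eqref{DW} and \eqref{Y} yield
\begin{equation}\label{poinc}
\int_\Omega|W|^2\,dx\leq C(X+\D).
\end{equation}

Combining \eqref{hess}, \eqref{trace} and \eqref{poinc} gives $X\leq C\D^{1/2}(X+\D)^{1/2}$. Hence $X\leq C\D$, and \eqref{quadest} follows.

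\emph{The energy.} Expanding the square and integrating by parts,
\[\int_\Omega|W|^2=\int_\Omega\big(|Du|^2-2u\dv\xi+|\xi|^2\big)=-N\int_\Omega u+\int_{\Omega\cap B_4}|x|^2+O(\D).\]
By \eqref{quadest} and \eqref{outer},
\[|\Omega|-N\int_\Omega u\leq\int_{\Omega\cap B_4}(1-|x|^2)+C\D\leq\int_{B_1}(1-|x|^2)+C\D,\]
which is \eqref{energy}.
\end{proof}

\subsection{The energy gap and the flow}
From now on constants depend on $N$ and $\Lambda$.

\begin{proof}[Proof of Theorem~\ref{gap}]
We use the notation of Section~\ref{volume}. If $\tilde\delta$ exceeds a small constant, then $\tilde\D\geq c$ by \eqref{deltaD}, and the claim is trivial. Otherwise \eqref{vt} holds with $k=1$, and Proposition~\ref{quad} applies to $\tilde\Omega$. Inequality \eqref{energy} reads $(N+2)v\leq N\tau+2+C\tilde\D$. Inserting this in \eqref{ratio},
\[\frac{\J(\Omega)}{\J_1}\leq\frac{N\tau+1}{(N+1)\tau^{N/(N+1)}}+C\tilde\D\leq1+C(\tau-1)^2+C\tilde\D.\]
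The second inequality holds because the fraction equals $1$ and has zero derivative at $\tau=1$. Finally $(\tau-1)^2\leq C\tilde\delta^2\leq C\tilde\D$, and $\J_1\tilde\D\leq Cr_*\D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dyn}]
By scaling space and time we may take $r_*=1$. For classical solutions \eqref{diss} is Hadamard's formula; see \cite[Section 3]{F}. So the energy is nonincreasing, and there are times $t_n\to\infty$ with $\D(\Omega_{t_n})\to0$. By Corollary~\ref{cor}, the limit of the energy belongs to the closed set $\{\J_1,\J_2,\dots\}$.

Now suppose $\J(\Omega_0)\leq\Lambda\J_1$ with $\Lambda<2^{1/(N+1)}$, and let $y(t)=\J(\Omega_t)-\J_1\geq0$. Theorem~\ref{gap} gives $y'=-\D\leq-cy$, so $y(t)\leq y(0)e^{-ct}$. It also gives
\[\D^{1/2}\leq C\D y^{-1/2}=-2C(\sqrt y)'\quad\text{while }y>0.\]
If $y$ reaches zero, then $\D=0$ from that time on. By \eqref{cs}, $\delta\leq C(\D^{1/2}+\D)$. The swept volume is bounded by the integral of $|\mathcal V_n|$, so for $s>t$
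\[|\Omega_s\Delta\Omega_t|\leq\int_t^s\delta(\Omega_{t'})\,dt'\leq C\sqrt{y(t)}+Cy(t)\leq C\sqrt{y(t)}.\]
Thus $\Omega_t$ converges in measure to a set $\Omega_\infty$, and $|\Omega_t\Delta\Omega_\infty|^2\leq Cy(t)$. Corollary~\ref{cor} at the times $t_n$ shows that $\Omega_\infty$ is a ball of radius $r_*$, up to a null set.
\end{proof}

\appendix
\section{Examples}\label{examples}
In each example $\Vol$ is chosen so that $\lambda(\Omega)=N$, and hence $r=1$.

\subsection{The exponent}
For $\Omega=B_{1+\e}$ we have $g=1+\e$, so $\delta\leq C\e$. The left side of \eqref{mainest} is at least $c\min_k\big||\Omega|-k\omega_N\big|\geq c\e$.

\subsection{The dependence on the volume}
Let $R=(N-1)/N$. On the cylinder $\{|x'|<R\}$, where $x=(x',x_N)$, the function $u_\infty=\frac1{2R}(R^2-|x'|^2)$ solves $-\Delta u_\infty=N$ and has unit gradient on the boundary. Let $\Omega_L$ be the portion $|x_N|<L$ of the cylinder, closed off by two fixed smooth caps inside the cylinder.

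The function $u_\infty-u$ is harmonic, bounded, and zero on the lateral boundary. It therefore decays exponentially away from the caps, together with its gradient. Hence $\delta(\Omega_L)\leq C$ for all $L\geq1$. On the other hand, every unit ball has measure at least $c$ outside the cylinder. So for any $k$ unit balls
\[\Big\|\one_{\Omega_L}-\sum_i\one_{B_1(z_i)}\Big\|_{L^1}\geq\max\{ck,\ |\Omega_L|-k\omega_N\}\geq c|\Omega_L|.\]

\subsection{Overlapping balls}
Let $N\geq3$. Fix a smooth $\varphi\geq0$ on $\R^{N-1}$, equal to $1$ on $B_2$ and supported in $B_3$. Let $z=(0,1-\e^2)$. Form $\Omega_+\subset B_1(z)$ by raising the lower boundary of this ball by $2\e^2\varphi(x'/\e)$. Then $\Omega_+\subset\{x_N>\e^2\}$, its boundary is uniformly $C^{1,1}$, and its volume and area differ from those of the ball by $O(\e^{N+1})$.

The harmonic function $q_z-u\geq0$ has boundary values of $C^{1,1/2}$ norm $O(\e^{1/2})$. So $|g-1|\leq C\e^{1/2}$ everywhere, and $g\leq1$ outside a cap of area $O(\e^{N-1})$. Since $\int(g-1)\,d\sigma=N|\Omega_+|-\sigma(\partial\Omega_+)=O(\e^{N+1})$, we get $\delta(\Omega_+)\leq C\e^{N-1/2}$.

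Let $\Omega$ be the union of $\Omega_+$ and its reflection in $\{x_N=0\}$. Then $\delta(\Omega)=o(\e^2)$. But $\Omega$ is within $O(\e^{N+1})$ in measure of two unit balls whose centers are $2-2\e^2$ apart. Its distance from every union of \emph{disjoint} unit balls is therefore at least $c\e^2$.

\subsection{The deviation $\int||Du|-1|\,d\sigma$}
Let $N=2$. We construct smooth simply connected domains with $\int_{\partial\Omega}|g-1|\,d\sigma\to0$ which converge in measure to a disc of area strictly between $\pi$ and $2\pi$. The mechanism is that of the non-Smirnov domains of Duren, Shapiro and Shields \cite{DSS}, which Zhang \cite{Z} used to obtain rough solutions of Serrin's problem.

By \cite{DSS,Pi} there is a nonzero positive singular measure on the unit circle whose Herglotz integral $\Psi$ satisfies $\sup_{\mathbb D}(1-|z|^2)|\Psi'(z)|<\infty$. After multiplying by a constant, we may assume that this supremum is at most $\frac12$ and that $b=\Psi(0)\in(0,\frac1{10})$. We have $\operatorname{Re}\Psi>0$, with radial limit zero almost everywhere. For $s\in(0,1)$ and $m\in\mathbb N$ define $F$ by
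\[F(0)=0,\qquad F'(z)=\exp\big(2b-\Psi(sz^m)\big).\]
By the Schwarz--Pick lemma, $(1-|z|^2)|F''/F'|\leq\frac12$. Becker's criterion \cite{Be} says that under this bound $F$ is univalent and extends to a quasiconformal map of the plane. Also $F$ is holomorphic with $F'\neq0$ near $\overline{\mathbb D}$. So $\Omega=F(\mathbb D)$ is a smooth Jordan domain.

Fix $s$ and let $m\to\infty$. The power series of $F$ shows that $F\to e^bz$ uniformly on $\overline{\mathbb D}$, so $\Omega\to B_{e^b}$ in measure. Moreover $|F'|^2\to e^{2b}$ boundedly and pointwise in $\mathbb D$. The function $u\circ F$ vanishes on the circle and solves $-\Delta(u\circ F)=2|F'|^2$. Its inner normal derivative $(g\circ F)|F'|$ therefore tends to $e^{2b}$ in $L^1(\partial\mathbb D)$. Consequently
\[\int_{\partial\Omega}|g-1|\,d\sigma=\int_0^{2\pi}\big|(g\circ F)|F'|-|F'|\big|\,d\theta\longrightarrow e^{2b}\int_0^{2\pi}\big(1-e^{-\operatorname{Re}\Psi(se^{i\theta})}\big)\,d\theta.\]
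The right side tends to zero as $s\to1$, by bounded convergence. A diagonal sequence gives the example.

\end{document}
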